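\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{introtheorem}{Theorem}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ci}{\mathbb{S}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
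\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Transcendence and rigidity of harmonic measures]{Transcendence and rigidity of harmonic measures on Mumford curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent W\"ustholz's analytic subgroup theorem determines the linear relations between the periods of a Riemann surface defined over a number field. On a Mumford curve, the part of the periods is played by residues along annuli, that is, by the values of the harmonic measures of Schneider and Teitelbaum.

We prove an analytic subgroup theorem for these $p$-adic periods, valid for every commutative algebraic group. It follows that every non-zero value of an algebraic harmonic measure is transcendental, and that all linear relations between such values come from the Jacobian. Further consequences are a transcendence criterion for residues on arbitrary curves, and the transcendence of $p$-adic values of hypergeometric series ${}_2F_1(a,b;1;x)$ at all non-zero algebraic points of the open unit disc.

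We also give two criteria for the boundary map between two Schottky groups to be a M\"obius transformation. One is arithmetic. The other holds in every characteristic and uses one measure at one point. Both cover the hyperelliptic curves left open by Cornelissen and Kool.
\end{abstract}

\maketitle

\section*{Introduction}

Two classical theorems recognise a compact hyperbolic Riemann surface from analytic data. The first is due to Mostow \cite{Mostow} and Kuusalo \cite{Kuusalo}: an isomorphism of cocompact Fuchsian groups is a conjugation as soon as its boundary map is absolutely continuous. The second concerns surfaces defined over number fields. By the analytic subgroup theorem of W\"ustholz (\cite{Wu}, \cite{HW}), the non-zero periods of regular algebraic differentials are transcendental, and all linear relations between them are explained by homomorphisms of Jacobians. In particular, two curves that share a single non-zero period have Jacobians with a common isogeny factor.

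Cornelissen and Kool \cite{CK} took up the first theorem for a Mumford curve $X=\Gamma\backslash(\PP^1-\Lambda)$, where $\Gamma$ is a nonarchimedean Schottky group with limit set $\Lambda$. They found that Patterson--Sullivan measure on $\Lambda$ detects only the reduction graph, and they turned to the \emph{harmonic measures} of Schneider \cite{Schneider} and Teitelbaum \cite{Teitelbaum}. The harmonic measure $\mu_\omega$ of a regular differential $\omega$ assigns to a disc in $\Lambda$ the residue of $\omega$ along an annulus around that disc. Their criterion for isomorphism asks that the boundary map respect the polynomial relations between these measures. Those relations are the equations of the canonical model, so hyperelliptic curves were left open.

In this paper we prove the nonarchimedean form of the second theorem, with the values of harmonic measures in the role of periods. We then return to the first.

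\subsection*{Example}
Let $p\geq5$, put $h(x)=((x-1)^2-p^2)((x-3)^2-p^2)$, and consider the curve of genus two
\[X\colon\quad y^2=(x^2-p^2)\,h(x).\]
Modulo $p$ it falls apart into the two rational curves $y=\pm x(x-1)(x-3)$, which meet in three points. So $X$ is a Mumford curve, and its reduction graph consists of two vertices joined by three edges. On the annulus $|p|<|x|<1$ both factors on the right have square roots. If $h(x)^{-1/2}=\sum b_nx^n$, then the residue of $dx/y$ along this annulus is
\[\sum_{n\geq0}\binom{2n}{n}\Big(\frac p2\Big)^{2n}b_{2n}.\]
This $p$-adic unit is the value of the harmonic measure of $dx/y$ on one of the three edges. Each term of the series is algebraic. We will show that the sum is transcendental.\\

To state the general result, let $K=\C_p$ and let $\Qb$ be the algebraic closure of $\Q$ in $K$. Let $G$ be a connected commutative algebraic group over $\Qb$. A \emph{loop} in $G$ is a rigid analytic homomorphism $\lambda\colon\Gm^\an\to G^\an$ over $K$. The loops form a group $\Pi(G)$; for an abelian variety, its rank is the toric rank of the semistable reduction. If $\omega$ is an invariant differential on $G$, then
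\[\lambda^*\omega=\langle\lambda,\omega\rangle\,\frac{dz}{z}\]
for a number $\langle\lambda,\omega\rangle\in K$, the \emph{period} of $\omega$ along $\lambda$. A \emph{circle} in a variety $Y$ is an analytic map $\sigma$ from the affinoid $\Ci=\{|z|=1\}$ to $Y^\an$, and $\Res_\sigma\omega$ is the coefficient of $dz/z$ in $\sigma^*\omega$. If $X$ and $\omega$ are defined over $\Qb$, we call the harmonic measure $\mu_\omega$ \emph{algebraic}. Table \ref{table} compares these notions with the complex ones.

\begin{table}[h]
\begin{tabular}{lll}
& Complex case & $p$-adic case\\ \hline
Loop & $\C/2\pi i\Z\to G(\C)$ & $\Gm^\an\to G^\an$\\
Group of loops & $H_1(G(\C),\Z)$ & $\Pi(G)$\\
Cycle on a curve & closed path & circle\\
Period & $\frac1{2\pi i}\oint\omega$ & $\Res_\sigma\omega$\\ \hline\hline
\end{tabular}
\caption{Complex and $p$-adic periods}
\label{table}
\end{table}

These periods occur in Andr\'e's work on $p$-adic Betti lattices \cite{AndreBetti}, and as $p$-adic values of the $G$-functions of a degenerating family \cite{AndreSurvey}. Let us explain why the known transcendence theorems do not reach them. There is a $p$-adic analytic subgroup theorem, due to Matev \cite{Matev} and to Fuchs and Pham \cite{FP}, and applied to $1$-motives with good reduction in \cite{MS}. It concerns logarithms of algebraic points. Over $\C$ a period is a logarithm of the origin, but the only $p$-adic logarithm of the origin is zero.

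The closest earlier work is that of Bertrand. He proved a Schneider--Lang criterion on the punctured line \cite{Be75} and settled the case of a Tate curve, where he also obtained algebraic independence (\cite{Be76}, \cite{Be78}; see also \cite{AndreG}). A criterion of that kind supposes that the whole tangent direction of the loop is algebraic. Our main result starts from a single linear relation.

\begin{introtheorem}\label{main}
Let $G$ be a connected commutative algebraic group over $\Qb$, let $\omega$ be an invariant differential on $G$ defined over $\Qb$, and let $\lambda$ be a loop in $G$. Then $\langle\lambda,\omega\rangle=0$ if and only if $\lambda$ takes its values in a connected algebraic subgroup of $G$, defined over $\Qb$, on which $\omega$ vanishes.
\end{introtheorem}

For curves this gives the following.

\begin{introtheorem}\label{residues}\mbox{}
\begin{itemize}
\item[\textup{(i)}] Let $Y$ be a smooth curve over $\Qb$, not necessarily proper, let $\omega$ be a regular differential on $Y$ over $\Qb$, and let $\sigma$ be a circle in $Y$. Then $\Res_\sigma\omega$ is either transcendental or a $\Q$-linear combination of the residues of $\omega$ at its poles. In particular, every non-zero value of an algebraic harmonic measure is transcendental.
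\item[\textup{(ii)}] Let $J$ be the product of the Jacobians of finitely many Mumford curves over $\Qb$. All $\Qb$-linear relations between the values of their algebraic harmonic measures come from endomorphisms of $J$, in the sense of Proposition \ref{tensor}. If $A_1,\dots,A_s$ represent the isogeny classes of simple factors of $J$, then these values, together with $1$, span a $\Qb$-vector space of dimension
\[1+\sum_{i=1}^s\frac{(\dim A_i)^2}{\operatorname{rank}\End(A_i)}.\]
For residues of differentials of the second kind, the sum is doubled.
\end{itemize}
\end{introtheorem}

For instance, if $X$ has genus $g$ and $\End(J)=\Z$, then $1$ and the $g^2$ entries of the matrix of residues are linearly independent over $\Qb$. Part (i) also shows that ${}_2F_1(a,b;1;x)$ is transcendental for $a,b\in\Z_{(p)}-\Z$ and \emph{every} algebraic $x$ with $0<|x|<1$ (Corollary \ref{hyper}). For general parameters, Pad\'e approximation gives linear independence over a fixed number field when $x$ is close to zero in terms of its height; see \cite{DHK}.

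We come back to rigidity. Let $k$ be any complete discretely valued field. Let $\alpha\colon\Gamma_1\to\Gamma_2$ be an isomorphism of Schottky groups of genus $g\geq2$ in $\PGL(2,k)$, with Mumford curves $X_1$ and $X_2$, and let $\f\colon\Lambda_1\to\Lambda_2$ be its boundary map, the $\alpha$-equivariant homeomorphism of the limit sets. The curves are isomorphic precisely if $\f$ is a M\"obius transformation for some $\alpha$ (\cite{Mumford}, Corollary 4.11). We call $\f$ \emph{absolutely continuous} if the two Patterson--Sullivan measures have the same dimension and $\f$ matches their null sets. A measure $\mu_\omega$ has \emph{full rank} if its values span a $\Q$-vector space of dimension $g$. Algebraic measures of full rank always exist, and if the Jacobian is simple, every non-zero algebraic measure has full rank (Lemma \ref{fullrank}).

\begin{introtheorem}\label{rigidity}\mbox{}
\begin{itemize}
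\item[\textup{(i)}] Let $\mu_1$ be a non-zero harmonic measure of even weight $\ell\geq4$ for $\Gamma_1$. Then $\f$ is M\"obius if and only if there is a harmonic measure $\mu_2$ of weight $\ell$ for $\Gamma_2$ such that $\f^*\mu_2$ has a non-zero density with respect to $\mu_1$ at one point \textup{(}Definition \ref{density}\textup{)}.
\end{itemize}
Suppose moreover that $k$ is finite over $\Q_p$, that $X_1$ and $X_2$ are defined over $\Qb$, and that $\f$ is absolutely continuous.
\begin{itemize}
\item[\textup{(ii)}] Let $\mu$ be an algebraic harmonic measure of full rank for $\Gamma_1$. Then $\f_*\mu$ is algebraic if and only if the Manin--Drinfeld period pairings of $\Gamma_1$ and $\Gamma_2$ agree under $\alpha$ up to roots of unity.
\item[\textup{(iii)}] The map $\f$ is M\"obius if and only if, for every subgroup of finite index in $\Gamma_1$, it carries algebraic harmonic measures to algebraic harmonic measures.
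\end{itemize}
\end{introtheorem}

No curve is excluded in Theorem \ref{rigidity}. Part (i) is a counterpart of Tukia's theorem on differentiability at one point \cite{Tukia}, and its proof is elementary. Parts (ii) and (iii) rest on Theorem \ref{main}.

The proof of Theorem \ref{main} follows Baker's method in the form given to it by W\"ustholz, and uses Philippon's zero estimate. Extrapolation to division points is borrowed from the complex theory of periods \cite{Masser}, and the idea of a Schwarz lemma on $\Gm$ is Bertrand's. The method works because a loop, unlike the $p$-adic exponential map, is defined on annuli of arbitrarily large modulus, on which the duplication formula controls its growth.

Our results concern linear relations only; see Remark \ref{open}. Strong results on polynomial relations between periods were announced very recently \cite{OpenAI}. We know that work only through accounts such as \cite{Wang}, where it is applied to complex periods, and we do not use it.

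Section \ref{sec1} proves Theorem \ref{main}. In Section \ref{sec2} we turn circles into loops and deduce Theorem \ref{residues}. Section \ref{sec3} deals with the boundary map.

\section{An analytic subgroup theorem for loops}\label{sec1}

In the first two sections $K=\C_p$, and algebraic groups are connected, commutative and written additively. The \emph{derivative} of a loop $\lambda$ is the image $u_\lambda\in\Lie(G)\otimes K$ of $z\,d/dz$, so that $\langle\lambda,\omega\rangle=\omega(u_\lambda)$. Since $\Gm^\an$ is connected and the characteristic is zero, a loop is determined by its derivative.

\subsection*{Laurent series}
For a non-zero analytic function $F=\sum_{j\in\Z}a_jz^j$ on $\Gm^\an$ and a real number $s$, put
\[\nu_F(s)=\max_j\,(\log|a_j|+js).\]
This function is convex, $\nu_{FF'}=\nu_F+\nu_{F'}$, and $\log|F(z)|\leq\nu_F(0)$ if $|z|=1$. The function $F$ has finitely many zeros in each closed annulus. Conversely, every effective divisor $\sum[a]$ on $\Gm^\an$ is the divisor of the convergent product $\prod_{|a|\geq1}(1-z/a)\prod_{|a|<1}(1-a/z)$.

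\begin{lemma}\label{schwarz}
If $F$ vanishes to order at least $T$ at $z=1$, then for all $s\geq0$,
\[2\nu_F(0)\leq\nu_F(s)+\nu_F(-s)-Ts.\]
\end{lemma}

\begin{proof}
Write $F=(z-1)^TF_1$. Then $\nu_F(s)=\nu_{F_1}(s)+T\max(s,0)$, and $\nu_{F_1}$ is convex.
\end{proof}

\subsection*{Growth of a loop}
Embed $G$ over $\Qb$ as a locally closed subvariety of $\PP^N$, with coordinates $X_0,\dots,X_N$ such that $X_0\neq0$ at the origin.

\begin{lemma}\label{growth}
Let $\lambda$ be a loop in $G$. There are analytic functions $\Theta=(\Theta_0,\dots,\Theta_N)$ on $\Gm^\an$ without common zero, and constants $c,\kappa\geq1$, such that $\lambda=(\Theta_0:\dots:\Theta_N)$ and
\[\tau(s):=\max_i\nu_{\Theta_i}(s)\leq c|s|^\kappa\qquad\text{for }|s|\geq1.\]
\end{lemma}

\begin{proof}
Let $\Theta_0$ be a function whose divisor is the pullback of $\{X_0=0\}$, and let $\Theta_i=\Theta_0\cdot\lambda^*(X_i/X_0)$. Near the origin, multiplication by $2$ is given by forms $R=(R_0,\dots,R_N)$ of a common degree $b$ which do not all vanish at the origin. After multiplying them by a power of $X_0$, we may assume $b\geq3$. The vectors $R(\Theta(z))$ and $\Theta(z^2)$ are proportional near $z=1$, hence everywhere. The second one is nowhere zero, so
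\[R(\Theta(z))=h(z)\,\Theta(z^2)\]
with $h$ analytic and non-zero. Since $\nu_h$ is bounded below by an affine function, there is a constant $c_1$ with $\tau(2s)\leq b\tau(s)+c_1(1+|s|)$ for all $s$.

For $s\geq1$, let $\tau^*(s)$ be the maximum of $0$ and the values of $\tau$ on $[-s,s]$. Then $\tau^*(2s)\leq b\tau^*(s)+2c_1s$. So the increasing function $\tau^*(s)+2c_1s$ is multiplied by at most $b$ when $s$ is doubled. The lemma follows, with $\kappa=\log_2b$.
\end{proof}

\subsection*{The zero estimate}
Let $W$ be a subspace of $\Lie(G)\otimes K$, and let $\exp$ be the formal exponential map of $G$. A form $P$ of degree $D$ \emph{vanishes to order $T$ along $W$} at $x\in G(K)$ if the power series $w\mapsto(P/X_i^D)(x+\exp w)$ on $W$ has no terms of degree less than $T$. Here $X_i$ is any coordinate that is non-zero at $x$. We need the following special case of Philippon's theorem.

\begin{theorem}[\cite{Philippon}, Th\'eor\`eme 2.1]\label{zero}
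There is a constant $c_G$, depending only on the embedded group $G$, with the following property. Let $\Sigma$ be a finite subgroup of $G(K)$. Suppose that a form of degree $D\geq1$, not identically zero on $G$, vanishes to order $T\geq1$ along $W$ at every point of $\Sigma$. Then there is a connected algebraic subgroup $H\neq G_K$ of $G_K$ such that
\[T^{\dim W/(W\cap\Lie H)}\cdot\#\big((\Sigma+H)/H\big)\leq c_G\,D^{\dim G-\dim H}.\]
\end{theorem}

\subsection*{The auxiliary function}
We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
The condition is clearly sufficient. Suppose that $\langle\lambda,\omega\rangle=0$.

\emph{Step 1: reduction.} If $\omega$ vanishes on two connected algebraic subgroups of $G_K$, then it vanishes on their sum. So there is a largest such subgroup. It is stable under all automorphisms of $K$ over $\Qb$, and is therefore defined over $\Qb$. We pass to the quotient, and so assume that
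\begin{equation}\label{nosub}
\text{$\omega$ vanishes on no non-zero connected algebraic subgroup of $G_K$.}
\end{equation}
We have to show that $\lambda$ is trivial. Assume that it is not. Then $G\neq0$, so $W=\ker\omega$ is a hyperplane in $\Lie(G)\otimes K$. It contains $u=u_\lambda\neq0$, and hence $n=\dim G\geq2$. Choose a basis $\partial_1,\dots,\partial_{n-1}$ of $W$ defined over $\Qb$, and regard its elements as invariant vector fields.

Embed $G$ as above and choose $\Theta$ and $\kappa$ as in Lemma \ref{growth}. Since $\lambda$ is not constant, its kernel has only finitely many points with $|z|=1$. So we can fix a prime number
\begin{equation}\label{choicem}
m>c_G(2n)^n
\end{equation}
such that $\Sigma=\{\lambda(\zeta):\zeta^m=1\}$ has order $m$. The points of $\Sigma$ are torsion points, so they lie in $G(\Qb)$. Choose homogeneous coordinates $\mathbf x_\zeta$ for $\lambda(\zeta)$ that are algebraic integers.

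\emph{Step 2: derivatives.} In a neighbourhood of the finite set $\Sigma\times\{0\}$, addition is given by forms $\mathbf A=(A_0,\dots,A_N)$ of some bidegree $(a,a)$, without common zero on that set. We take their coefficients to be algebraic integers. Let $\mathbf y=(1,X_1/X_0,\dots,X_N/X_0)$, a vector of functions on $G$ that are regular at the origin. For a form $P$ of degree $D$ and a multi-index $\beta=(\beta_1,\dots,\beta_{n-1})$, put
\[P_\beta(X)=\big(\partial^\beta P(\mathbf A(X;\mathbf y))\big)(0),\]
where the derivations act on $\mathbf y$. This is a form of degree $aD$ in $X$, whatever the size of $\beta$. For $y$ near the origin, $\mathbf A(\mathbf x_\zeta;\mathbf y(y))$ is a vector of homogeneous coordinates for $\lambda(\zeta)+y$. Therefore $P$ vanishes to order $T$ along $W$ at $\lambda(\zeta)$ if and only if $P_\beta(\mathbf x_\zeta)=0$ for all $|\beta|<T$.

Let $E$ be a number field over which $G$, its embedding, the $\partial_i$, the $\mathbf x_\zeta$ and $\mathbf A$ are defined. For a large integer $t$, put
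\[D=2n\,t^{n-1},\qquad T=t^n,\]
so that $D\leq T$. From now on, $c$ denotes various positive constants that do not depend on $t$.

The $\partial_i$ preserve the coordinate ring of an affine neighbourhood of the origin on which $\mathbf y$ is regular. The usual estimate for derivatives in a finitely generated ring (\cite{Lang}, III.2) gives a positive integer $d$, independent of $t$, with the following property. If $P$ is a monomial of degree $D$ and $|\beta|<2T$, then the coefficients of $d^TP_\beta$ are integers of $E$ whose complex conjugates are at most $T^{cT}$ in absolute value.

\emph{Step 3: construction.} Choose $n+1$ of the coordinates $X_i$ that are algebraically independent on the cone over $G$. We look for a form $P$ of degree $D$ in these coordinates that vanishes to order $2T$ along $W$ at the origin. This imposes at most $(2T)^{n-1}$ linear equations on at least $D^n/n!\geq2(2T)^{n-1}$ unknowns. By Siegel's lemma (\cite{Lang}, I.2), there is a non-zero solution in integers of $E$ whose conjugates are at most $T^{cT}$. The form $P$ is not identically zero on $G$. For $|\beta|<2T$, the form $d^TP_\beta$ has integral coefficients, and the numbers $d^TP_\beta(\mathbf x_\zeta)$ are integers of $E$ whose conjugates are at most $T^{cT}$. Taking norms, we find for the $p$-adic absolute value that
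\begin{equation}\label{liouville}
P_\beta(\mathbf x_\zeta)=0\qquad\text{or}\qquad\log|P_\beta(\mathbf x_\zeta)|\geq-cT\log T.
\end{equation}

\emph{Step 4: extrapolation.} Fix $\beta$ with $|\beta|<T$, and let $F(z)=P_\beta(\Theta(z))$. We claim that $F$ vanishes to order at least $T$ at $z=1$. As formal power series, $\lambda(e^\xi)=\exp(\xi u)$. So, with $w=\sum w_i\partial_i$, the series
\[P\big(\mathbf A(\Theta(e^\xi);\mathbf y(\exp w))\big)\qquad\text{and}\qquad P\big(\mathbf y(\exp(\xi u+w))\big)\]
differ by a unit of $K[[\xi,w_1,\dots,w_{n-1}]]$. Because $u\in W$, the second series has no terms of degree less than $2T$. The coefficient of $w^\beta/\beta!$ in the first one is $F(e^\xi)$. This proves the claim.

Suppose that $F\neq0$, and take $s=t^{1/\kappa}$, so that $Ds^\kappa=2nT$. By Lemma \ref{growth},
\[\nu_F(\pm s)\leq cT+aD\,\tau(\pm s)\leq cT.\]
Now Lemma \ref{schwarz} gives $\log|F(\zeta)|\leq cT-Ts/2$ for $\zeta^m=1$. The vector $\Theta(\zeta)$ is a fixed non-zero multiple of $\mathbf x_\zeta$, and $P_\beta$ is homogeneous of degree $aD$. Hence
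\[\log|P_\beta(\mathbf x_\zeta)|\leq cT-\tfrac12\,T\,t^{1/\kappa}.\]
For large $t$ this rules out the second alternative in \eqref{liouville}, so $P_\beta(\mathbf x_\zeta)=0$. The same is obvious if $F=0$. Thus $P$ vanishes to order $T$ along $W$ at every point of $\Sigma$.

\emph{Step 5: contradiction.} Let $H$ be the subgroup given by Theorem \ref{zero}, and let $e=n-\dim H\geq1$. If $\Lie H$ is not contained in the hyperplane $W$, then $W/(W\cap\Lie H)$ has dimension $e$, and so $T^e\leq c_GD^e$. This is false for large $t$. Therefore $\Lie H\subseteq W$, and $H=0$ by \eqref{nosub}. The zero estimate now reads
\[T^{n-1}m\leq c_GD^n=c_G(2n)^nT^{n-1},\]
which contradicts \eqref{choicem}.
\end{proof}

\begin{corollary}\label{algvalue}
Let $G$, $\omega$ and $\lambda$ be as in Theorem \ref{main}. If $\langle\lambda,\omega\rangle$ is algebraic, then there are an algebraic homomorphism $\lambda_0\colon\Gm\to G$ and an integer $m\neq0$ with $m\langle\lambda,\omega\rangle=\langle\lambda_0,\omega\rangle$.
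\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the loop $z\mapsto(\lambda(z),z)$ in $G\times\Gm$ and the differential $\omega-\langle\lambda,\omega\rangle\,dz/z$. The resulting subgroup $H$ projects onto $\Gm$. Vector groups and abelian varieties have no non-trivial characters, so this projection is non-trivial on the maximal torus of $H$. Hence $H$ has a cocharacter $z\mapsto(\lambda_0(z),z^m)$ with $m\neq0$, and the differential vanishes on it.
\end{proof}

\section{Residues and harmonic measures}\label{sec2}

\subsection*{From circles to loops}
By Chevalley's theorem, $G$ is an extension of an abelian variety $A$ by a group $L\cong\Gm^a\times\Ga^b$. A loop in $\Ga$ is trivial, because an exact differential has no residue. A loop in $\Gm$ is algebraic, because the units on an analytic torus are the monomials.

\begin{lemma}\label{lift}
Every loop in $A$ lifts to a loop in $G$.
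\end{lemma}

\begin{proof}
By Kiehl's Theorems A and B \cite{Kiehl}, $H^1(\Gm^\an,\mathcal O)=0$, and every line bundle on $\Gm^\an$ has a non-zero section. All divisors are principal, so the line bundle is trivial. Hence $L$-torsors on $\Gm^\an$ are trivial, and a loop in $A$ has an analytic lift $\lambda$ with $\lambda(1)=0$.

Consider the map $c(z,w)=\lambda(zw)-\lambda(z)-\lambda(w)$, with values in $L$. Its components in $\Gm$ are monomials that equal $1$ for $z=1$ and for $w=1$, so they are trivial. Thus $c$ is a vector of Laurent series, and
\[c(z,w)=c(w,v)+c(z,wv)-c(zw,v).\]
Let $c_0(z)$ be the constant term of $c(z,v)$ as a series in $v$. Taking constant terms gives $c(z,w)=c_0(w)+c_0(z)-c_0(zw)$. So $\lambda+c_0$ is a homomorphism.
\end{proof}

\begin{lemma}\label{circle}
For every circle $\sigma$ in $G$ there is a unique loop $[\sigma]$ such that $\langle[\sigma],\omega\rangle=\Res_\sigma\omega$ for all invariant differentials $\omega$.
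\end{lemma}

\begin{proof}
Uniqueness is clear. Call a circle \emph{small} if it factors through an open polydisc. Invariant differentials are closed, and closed differentials on an open polydisc are exact. So they have residue zero along a small circle, and it suffices to find a loop $\lambda$ such that $\sigma-\lambda$ is small.

We first make an observation. Let $G'\to G''$ be an extension with kernel $L'\cong\Gm^{a'}\times\Ga^{b'}$, and let $\sigma'$ be a circle in $G'$ whose image in $G''$ is small. Then $\sigma'$ becomes small after subtracting a cocharacter of $L'$. Indeed, $\Ci$ is affinoid, so we may shrink the polydisc until it lies in a closed one, over which the torsor $G'\to G''$ is trivial. Then $\sigma'$ is the sum of a small circle and a circle in $L'$. The components of the latter in $\Ga$ are bounded. Its components in $\Gm$ are units on $\Ci$, hence of the form $cz^j(1+\epsilon(z))$ with $\sup|\epsilon|<1$. Removing the factors $z^j$ proves the observation.

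By Raynaud's uniformization \cite{BL}, $A^\an$ is the quotient by a lattice of an extension $\tilde A$ of an abelian variety $A_0$ with good reduction by a torus. The Berkovich space of $\Ci$ is contractible, so the image of $\sigma$ in $A$ lifts to $\tilde A$. The induced map $\Ci\to A_0^\an$ extends to a semistable formal model of $\Ci$. The special fibre of that model is connected and has rational components, so it is mapped to a point. The circle in $A_0$ therefore lies in one residue class, which is an open polydisc.

Applied to $\tilde A\to A_0$, the observation gives a loop in $A$ whose difference with the image of $\sigma$ is small. Lift this loop to $G$ by Lemma \ref{lift}, subtract it from $\sigma$, and apply the observation to $G\to A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{residues}, part \textup{(i)}]
After removing an algebraic point outside the circle, we may assume that $Y$ is the complement of $r\geq1$ points $P_1,\dots,P_r$ in a smooth projective curve. Let $\mathfrak m$ be an effective divisor with this support that bounds the poles of $\omega$, and let $\iota\colon Y\to G$ be the map to the generalized Jacobian of modulus $\mathfrak m$. Then $\iota^*$ identifies the invariant differentials on $G$ with the differentials whose poles are bounded by $\mathfrak m$, and the maximal torus of $G$ has dimension $r-1$ (\cite{Serre}, Chapter V).

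Let $\lambda_i$ be the loop attached by Lemma \ref{circle} to a circle of small radius around $P_i$. Its periods are the residues at $P_i$. They vanish for everywhere regular differentials, so $\lambda_i$ has trivial image in the Jacobian and is a cocharacter of the torus. The residue theorem is the only linear relation between the residues at the $P_i$. Hence the $\lambda_i$ generate a subgroup of finite index in the group of cocharacters. Now apply Corollary \ref{algvalue} to the loop $[\iota\circ\sigma]$.
\end{proof}

\begin{corollary}\label{hyper}
Let $a,b$ be rational numbers that are not integers and whose denominators are prime to $p$. For every $x\in\Qb$ with $0<|x|<1$, the $p$-adic number
\[{}_2F_1(a,b;1;x)=\sum_{n\geq0}\frac{(a)_n(b)_n}{n!^2}\,x^n\]
is transcendental.
\end{corollary}

\begin{proof}
The numbers $(a)_n/n!$ and $(b)_n/n!$ lie in $\Z_p$. So the sum is a unit, and the binomial series define a branch of the algebraic function $y=(1-z)^{-a}(1-x/z)^{-b}$ on $|x|<|z|<1$. The sum is the residue of $\omega=y\,dz/z$ along a circle in this annulus, on the curve with function field $\Qb(z,y)$. The poles of $\omega$ lie over $z=0,x,1,\infty$, where $y$ has the exponents $b,-b,-a,a$. None of these is an integer, so $\omega$ has residue zero at every pole. Now use Theorem \ref{residues}(i).
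\end{proof}

\subsection*{Abelian varieties}
Let $A$ be an abelian variety over $\Qb$ and let $A^\natural$ be its universal vector extension. The invariant differentials on $A^\natural$ are functorially identified with $H^1_\dR(A/\Qb)$; see \cite{MM}. No proper algebraic subgroup of $A^\natural$ projects onto $A$, since it would split a non-zero pushout of the universal extension. By Lemma \ref{lift}, a loop in $A$ has a unique lift to $A^\natural$. So $\langle\lambda,\omega\rangle$ is defined for $\lambda\in\Pi(A)$ and $\omega\in H^1_\dR(A/\Qb)$, and $\langle\psi\circ\lambda,\omega\rangle=\langle\lambda,\psi^*\omega\rangle$ for every endomorphism $\psi$. There are no further linear relations:

\begin{proposition}\label{tensor}
Let $R=\End(A)\otimes\Q$. The period map
\[H^1_\dR(A/\Qb)\otimes_R(\Pi(A)\otimes\Q)\to K,\qquad\omega\otimes\lambda\mapsto\langle\lambda,\omega\rangle,\]
is injective, and its image contains no non-zero algebraic number.
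\end{proposition}

\begin{proof}
Suppose that $\sum_{i=1}^m\langle\lambda_i,\omega_i\rangle$ is algebraic, where $\lambda_i\in\Pi(A)$. This sum is the period of $\omega=\sum\pr_i^*\omega_i$ along the loop $\lambda=(\lambda_1,\dots,\lambda_m)$ in $A^m$. Let $A'$ be the smallest abelian subvariety of $A^m$ that contains the loop. The group $A'^\natural$ contains no torus, so the sum is zero by Corollary \ref{algvalue}. Theorem \ref{main} gives a subgroup of $A'^\natural$ that contains the lifted loop and on which $\omega$ vanishes. It projects onto $A'$ by minimality, so it equals $A'^\natural$. Thus $\omega$ restricts to zero in $H^1_\dR(A'/\Qb)$.

By Poincar\'e's reducibility theorem there is a projector $(\pi_{ij})\in M_m(R)$ with image $A'$. Then $\lambda_i=\sum_j\pi_{ij}\lambda_j$ and $\sum_i\pi_{ij}^*\omega_i=0$. Therefore
\[\sum_i\omega_i\otimes\lambda_i=\sum_j\Big(\sum_i\pi_{ij}^*\omega_i\Big)\otimes\lambda_j=0.\qedhere\]
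\end{proof}

\subsection*{Mumford curves}
Let $\Gamma\subseteq\PGL(2,k)$ be a Schottky group of genus $g$, with limit set $\Lambda$, Mumford curve $X$ and Jacobian $J$. Let $\mathcal T$ be the subtree of the Bruhat--Tits tree spanned by $\Lambda$. An oriented edge $e$ determines a compact open set $U(e)\subseteq\Lambda$ and an annulus around it. We recall the uniformization of $J$ from \cite{MD} and (\cite{GvdP}, Chapter VI).

The formula $\mu_\omega(U(e))=\Res_e\omega$ identifies the regular differentials on $X$ with the $\Gamma$-invariant, finitely additive, $K$-valued measures of total mass zero on the compact open subsets of $\Lambda$. This space is $M\otimes K$, where $M=H_1(\Gamma\backslash\mathcal T,\Z)$ is the lattice of measures with integer values. An element $\gamma\in\Gamma$ defines a closed path in the graph, and so a measure $\mu_\gamma\in M$. Let $\T=\Hom(M,\Gm)$. There is a symmetric \emph{period pairing} $Q\colon M\times M\to k^*$ such that
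\[J^\an=\T^\an/\{Q(\mu,\cdot):\mu\in M\},\]
and the logarithmic differential of the character $\mu\in M$ has harmonic measure $\mu$. The pair $(M,Q)$ determines $J$ with its principal polarization. The valuation of $Q(\mu,\mu')$ is the positive definite form
\begin{equation}\label{form}
(\mu,\mu')=\sum_e\mu(U(e))\,\mu'(U(e)),
\end{equation}
where $e$ runs over the unoriented edges of $\Gamma\backslash\mathcal T$.

Since $\Gm^\an$ is simply connected, every loop in $J$ lifts to a cocharacter of $\T$. Hence
\begin{equation}\label{loops}
\Pi(J)=\Hom(M,\Z),\qquad\langle\lambda,\omega\rangle=\lambda(\mu_\omega),\qquad\Pi(J)\otimes K=\Lie(J)\otimes K.
\end{equation}
The group $\Pi(J)$ is generated by the evaluations $\lambda_e\colon\mu\mapsto\mu(U(e))$. The last equality in \eqref{loops} passes to products of such Jacobians and, by Poincar\'e's theorem, to their abelian subvarieties.

\begin{proof}[Proof of Theorem \ref{residues}, part \textup{(ii)}]
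By \eqref{loops}, the values of the algebraic harmonic measures span the image of $H^0(J,\Omega^1)\otimes_R(\Pi(J)\otimes\Q)$ under the period map. The algebra $R$ is semisimple, so this tensor product is a subspace of the one in Proposition \ref{tensor}, and it is the direct sum of the corresponding spaces for $A_1,\dots,A_s$. Put $g_i=\dim A_i$ and $e_i=\operatorname{rank}\End(A_i)$. The group $\Pi(A_i)$ has rank $g_i$, so $\Pi(A_i)\otimes\Q$ has dimension $g_i/e_i$ over the division algebra $\End(A_i)\otimes\Q$. The $i$-th summand therefore has dimension $g_i^2/e_i$, and the formula follows from Proposition \ref{tensor}.

Now let $\omega$ be of the second kind on one of the curves, and let $Y$ be an affine open subset over $\Qb$ on which $\omega$ is regular and which contains a given circle $\sigma$. The Abel--Jacobi map lifts to $\iota\colon Y\to J^\natural$. Up to an exact differential, $\omega$ is the pullback of the invariant differential that represents its class. So $\Res_\sigma\omega$ is the period of that class along $[\iota\circ\sigma]$. If $\sigma$ runs once around the annulus of $e$, this loop is the lift of $\lambda_e$, because the two have the same periods on regular differentials. The residues thus span the whole image of the period map, and we conclude as before, using $\dim H^1_\dR(A_i/\Qb)=2g_i$.
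\end{proof}

\begin{lemma}\label{fullrank}
If $X$ is defined over $\Qb$, then it has an algebraic harmonic measure of full rank. If $J$ is simple, every non-zero algebraic harmonic measure has full rank.
\end{lemma}

\begin{proof}
By \eqref{loops}, $\mu_\omega$ has full rank if and only if $\langle\lambda,\omega\rangle\neq0$ for all loops $\lambda\neq0$. By Theorem \ref{main}, this holds if $\omega$ vanishes on no non-zero abelian subvariety. That proves the second statement. For the first, note that all abelian subvarieties are images of endomorphisms, so that they are defined over one number field $E$. Take an $\omega$ whose coordinates in an $E$-rational basis are algebraic and linearly independent over $E$.
\end{proof}

\section{Rigidity of the boundary map}\label{sec3}

Now $k$ is any complete discretely valued field, and $K$ is a complete algebraically closed extension. We choose the coordinate on $\PP^1(K)$ such that $\infty$ lies in neither limit set. An element $\gamma\neq1$ of a Schottky group has an attracting fixed point $\gamma^+$, a repelling fixed point $\gamma^-$, and a multiplier $q(\gamma)=\gamma'(\gamma^+)$ with $0<|q(\gamma)|<1$. The boundary map satisfies $\f(\gamma^\pm)=\alpha(\gamma)^\pm$. In genus at least two, $\Lambda$ is a Cantor set in which every orbit is dense, and the pairs $(\gamma^+,\gamma^-)$ are dense in $\Lambda\times\Lambda$. We write
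\[[a,b;c,d]=\frac{(a-c)(b-d)}{(a-d)(b-c)}.\]

\subsection*{Multipliers}
Both of our criteria reduce to the next lemma. Recovering cross-ratios from multipliers is a standard device in the study of marked length spectra; compare \cite{Otal}.

\begin{lemma}\label{multiplier}
Suppose that there is an integer $w\geq1$ such that $q(\gamma)^w=q(\alpha(\gamma))^w$ for all $\gamma\neq1$ in $\Gamma_1$. Then $\f$ is M\"obius.
\end{lemma}

\begin{proof}
Let $\gamma,\delta\in\Gamma_1$ have four distinct fixed points. Represent $\gamma$ by the matrix with eigenvalues $1$ and $q(\gamma)$. Its powers tend to the projector with image $\gamma^+$ and kernel $\gamma^-$. Do the same for $\delta$. Then the trace of $\gamma^n\delta^n$ tends to $[\gamma^+,\delta^+;\delta^-,\gamma^-]\neq0$. The determinant tends to zero, so the dominant eigenvalue has the same limit as the trace. Hence
\[\lim_{n\to\infty}\frac{q(\gamma)^nq(\delta)^n}{q(\gamma^n\delta^n)}=[\gamma^+,\delta^+;\delta^-,\gamma^-]^2.\]
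The same formula holds in $\Gamma_2$. By density, $\f$ preserves the $2w$-th power of every cross-ratio.

For the rest of this proof, change coordinates on both sides so that $\f$ fixes three limit points $0,1,\infty$. For any other limit point $x$ we then have $\f(x)=\zeta x$ and $1-\f(x)=\zeta'(1-x)$, where $\zeta$ and $\zeta'$ are $2w$-th roots of unity. If $\zeta\neq\zeta'$, these equations determine $x$. If $\zeta=\zeta'$, they give $\zeta=1$. So $\f(x)=x$ with finitely many exceptions, and by continuity there are none.
\end{proof}

\subsection*{Measures of higher weight}
Let $\ell=2r+2$ with $r\geq1$, and let $f(z)\,dz^{r+1}$ be a regular $(r+1)$-fold differential on $X$. Following \cite{Schneider} and \cite{Teitelbaum}, put
\[\int_{U(e)}P\,d\mu_f=\Res_e(Pf\,dz)\]
for polynomials $P$ of degree at most $2r$. By the residue theorem this extends additively to all compact open sets $U\subseteq\Lambda$. The case $P=1$ is the \emph{harmonic measure $\mu=\mu_f$ of weight $\ell$}. We call it non-zero if $\mu(U)\neq0$ for some $U$; such measures exist for every $\Gamma$ (Remark \ref{exist}). The invariance of $f\,dz^{r+1}$ gives
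\begin{equation}\label{conformal}
\int_{\gamma U}P\,d\mu=\int_UP(\gamma y)\,\gamma'(y)^{-r}\,d\mu(y)\qquad(\gamma\in\Gamma).
\end{equation}
So $\mu$ transforms like a Patterson--Sullivan measure of dimension $-r$, with the derivative in place of its absolute value.

A \emph{ball} is a proper non-empty subset of $\Lambda$ cut out by a closed disc of positive radius in $K$. We write $|B|$ for its diameter. There is a constant $C$ such that
\begin{equation}\label{moments}
\Big|\int_B(y-a)^j\,d\mu(y)\Big|\leq C\,|B|^{j-r}\qquad(a\in B,\ 0\leq j\leq2r).
\end{equation}
Indeed, the left side is at most $\|f\|\cdot|B|^{j+1}$, where $\|\cdot\|$ is the Gauss norm of the smallest disc containing $B$. That disc is a vertex of $\mathcal T$, the number $\|f\|\cdot|B|^{r+1}$ depends only on its $\Gamma$-orbit, and there are finitely many orbits. Thus $|B|^{-r}$ is the natural size of $\mu(B)$, and we measure errors against it.

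\begin{definition}\label{density}
Let $\mu_1$ and $\mu_2$ be harmonic measures of weight $2r+2$ for $\Gamma_1$ and $\Gamma_2$. We say that $\f^*\mu_2$ has \emph{density} $h\in K$ with respect to $\mu_1$ at $x\in\Lambda_1$ if, for every $\epsilon>0$, the inequality
\[|\mu_2(\f(B))-h\mu_1(B)|\leq\epsilon\,|B|^{-r}\]
holds for all balls $B$ in some neighbourhood of $x$.
\end{definition}

For $\xi\in\Lambda$, put $I_\mu(U,\xi)=\int_U(y-\xi)^{2r}\,d\mu(y)$.

\begin{lemma}\label{nonvanishing}
If $\mu$ is non-zero, then for every $\xi\in\Lambda$ there is a compact open set $U$ with $\xi\notin U$ and $I_\mu(U,\xi)\neq0$.
\end{lemma}

\begin{proof}
From \eqref{conformal} and the identity $(\gamma y-\gamma\xi)^2=\gamma'(y)\gamma'(\xi)(y-\xi)^2$ we get $I_\mu(\gamma U,\gamma\xi)=\gamma'(\xi)^rI_\mu(U,\xi)$. So the set of $\xi$ for which the lemma fails is invariant. It is also closed, so it is empty or equal to $\Lambda$. In the second case the polynomial $I_\mu(U,\cdot)$ has infinitely many zeros for every $U\neq\Lambda$. Its coefficient of degree $2r$ is $\mu(U)$, and hence $\mu=0$.
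\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}, part \textup{(i)}]
If $\f$ is M\"obius, transport the differential that defines $\mu_1$ to $X_2$. Its measure satisfies $\mu_2(\f(B))=\int_B\f'(y)^{-r}d\mu_1(y)$. Expand the integrand around a point of $B$ and use \eqref{moments}. This shows that $\f^*\mu_2$ has density $\f'(x)^{-r}$ at every point $x$.

Conversely, suppose that the density at $x$ is $h\neq0$. Fix $\gamma\neq1$ in $\Gamma_1$, and put $q_1=q(\gamma)$ and $q_2=q(\alpha(\gamma))$. For $\delta\in\Gamma_1$, let $g_n=\delta\gamma^n$. For $y\neq\gamma^-$ in $\Lambda_1$,
\[q_1^{-n}g_n'(y)=\delta'(\gamma^ny)\Big(\frac{\gamma^ny-\gamma^-}{y-\gamma^-}\Big)^2\longrightarrow\delta'(\gamma^+)\Big(\frac{\gamma^+-\gamma^-}{y-\gamma^-}\Big)^2.\]
So the polynomials $q_1^{rn}g_n'(y)^{-r}$ converge to a non-zero multiple of $(y-\gamma^-)^{2r}$. By \eqref{conformal}, and by the same computation in $\Gamma_2$, there are non-zero constants $C_1,C_2$, depending on $\gamma$ and $\delta$, such that
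\begin{equation}\label{limits}
q_1^{rn}\mu_1(g_nB)\to C_1I_{\mu_1}(B,\gamma^-),\qquad q_2^{rn}\mu_2(\f(g_nB))\to C_2I_{\mu_2}(\f(B),\f(\gamma^-))
\end{equation}
for every ball $B$. Assume that $\gamma^-\notin B$, and let $a\in B$. The pole of $g_n$ tends to $\gamma^-$. So for large $n$, the set $g_nB$ is a ball of diameter $|g_n'(a)|\,|B|$, and it tends to $\delta\gamma^+$. It follows that
\begin{equation}\label{size}
|g_nB|^r\,|\mu_1(g_nB)|\longrightarrow|B|^r\,|a-\gamma^-|^{-2r}\,|I_{\mu_1}(B,\gamma^-)|.
\end{equation}
This limit does not depend on $\delta$.

Compact open sets are finite disjoint unions of balls. By Lemma \ref{nonvanishing}, we can therefore fix a ball $B$, not containing $\gamma^-$, for which the limit \eqref{size} is positive. Let $0<\epsilon<1$. If $\delta\gamma^+$ is close enough to $x$, then
\begin{equation}\label{ratio}
\rho_n:=\frac{\mu_2(\f(g_nB))}{h\,\mu_1(g_nB)}\quad\text{satisfies}\quad|\rho_n-1|\leq\epsilon\quad\text{for large }n.
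\end{equation}
In particular $\mu_2$ is non-zero. Lemma \ref{nonvanishing} gives a ball $B'\subseteq\Lambda_1$, not containing $\gamma^-$, for which the second limit in \eqref{limits} is non-zero. For the same $\delta$, the density condition gives $\mu_2(\f(g_nB'))=O(|q_1|^{-rn})$. Hence $|q_2|\geq|q_1|$.

By \eqref{ratio} and the first limit in \eqref{limits}, the sequence $q_2^{rn}\mu_2(\f(g_nB))$ is now bounded away from zero. So both limits in \eqref{limits} are non-zero for $B$, and $\rho_{n+1}/\rho_n$ tends to $(q_1/q_2)^r$. Then \eqref{ratio} gives $|(q_1/q_2)^r-1|\leq\epsilon$. Since $\epsilon$ is arbitrary, $q_1^r=q_2^r$, and Lemma \ref{multiplier} applies.
\end{proof}

\begin{remark}\label{exist}
Non-zero measures of weight four exist in every characteristic. By the Poisson formula of \cite{Teitelbaum}, a quadratic differential $f\,dz^2$ is determined by the integrals of $1,y,y^2$ over all $U$. If $\mu_f=0$, then \eqref{conformal} gives $\int_U(y-\xi)^2d\mu_f=0$ for infinitely many $\xi\in K$. So $\int_Uy^2d\mu_f=2\int_Uy\,d\mu_f=0$, and then $U\mapsto\int_Uy\,d\mu_f$ is an invariant measure of mass zero. Such $f$ therefore form a space of dimension at most $g$, and $g<3g-3$.
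\end{remark}

\subsection*{Algebraic measures}
We now make the assumptions of parts (ii) and (iii), with $K=\C_p$. By Coornaert's theorem, in the form given in (\cite{CK}, Theorem 1.3), the absolutely continuous map $\f$ is induced by an equivariant isometry $\mathcal T_1\to\mathcal T_2$. This is all that we use, and it remains true for subgroups of finite index. The map $\f_*$ sends $\mu_\gamma$ to $\mu_{\alpha(\gamma)}$ and preserves the form \eqref{form}. We use it to identify the two lattices $M$ and the two tori $\T$. We are left with two period pairings $Q_1,Q_2$ on $M$ with the same valuation.

\begin{proof}[Proof of Theorem \ref{rigidity}, parts \textup{(ii)} and \textup{(iii)}]
(ii) If $Q_1^m=Q_2^m$ with $m\geq1$, then the $m$-th power map on $\T$ induces an isogeny $J_2\to J_1$. Like every homomorphism between these abelian varieties, it is defined over $\Qb$. It acts on harmonic measures as $m\f_*$, so $\f_*\mu$ is algebraic.

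Conversely, let $\mu=\mu_{\omega_1}$ and $\f_*\mu=\mu_{\omega_2}$ with $\omega_1,\omega_2$ defined over $\Qb$. Let $A'$ be the largest abelian subvariety of $J_1\times J_2$ on which $\omega=\pr_1^*\omega_1-\pr_2^*\omega_2$ vanishes. The period of $\omega$ along a loop $(\lambda_1,\lambda_2)$ is $(\lambda_1-\lambda_2)(\mu)$. Since $\mu$ has full rank, it vanishes exactly when $\lambda_1=\lambda_2$. By Theorem \ref{main}, $\Pi(A')$ is therefore the diagonal in $\Hom(M,\Z)^2$. This group spans $\Lie(A')\otimes K$, so both projections $A'\to J_i$ are isogenies.

Choose an isogeny $\psi\colon J_2\to J_1$ and an integer $m\geq1$ with $\psi\circ\pr_2=m\pr_1$ on $A'$. Then $\psi$ multiplies every loop by $m$, so it is induced by the $m$-th power map on $\T$. For each $\nu\in M$ there is thus a $\nu'\in M$ with $Q_2(\nu,\cdot)^m=Q_1(\nu',\cdot)$. Taking valuations gives $\nu'=m\nu$, because \eqref{form} is non-degenerate. Hence $Q_2^m=Q_1^m$.

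(iii) A subgroup $\Gamma'$ of finite index in $\Gamma_1$ defines a finite \'etale cover of $X_1$, which is again defined over $\Qb$. If $\f$ is M\"obius, it induces an isomorphism with the corresponding cover of $X_2$. This isomorphism is defined over $\Qb$, so it preserves algebraic measures.

For the converse, let $w$ be the number of roots of unity in $k$. By Lemma \ref{fullrank} and part (ii), the period pairings $Q_{\Gamma'}$ and $Q_{\alpha(\Gamma')}$ have the same $w$-th power, for every $\Gamma'$. Let $\gamma\in\Gamma_1$ generate a maximal cyclic subgroup. If $\gamma\in\Gamma'$, the product formula of \cite{MD} states that
\[Q_{\Gamma'}(\mu_\gamma,\mu_\gamma)=q(\gamma)\prod_\delta\,[\gamma^+,\gamma^-;\delta\gamma^+,\delta\gamma^-],\]
where $\delta$ runs over the non-trivial double cosets in $\langle\gamma\rangle\backslash\Gamma'/\langle\gamma\rangle$. This is a subproduct of the convergent product for $\Gamma_1$, whose factors tend to $1$. By a theorem of Hall \cite{Hall}, $\langle\gamma\rangle$ is the intersection of a decreasing sequence of subgroups $\Gamma'$ of finite index. Along this sequence, each factor eventually disappears, and so $Q_{\Gamma'}(\mu_\gamma,\mu_\gamma)$ tends to $q(\gamma)$. The same holds in $\Gamma_2$, and therefore $q(\gamma)^w=q(\alpha(\gamma))^w$. Every non-trivial element of $\Gamma_1$ is a positive power of such a $\gamma$, so Lemma \ref{multiplier} finishes the proof.
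\end{proof}

\begin{remark}
The roots of unity in part (ii) are already visible in genus one, where the Tate curves with parameters $q$ and $-q$ are isogenous. By Torelli's theorem, they leave at most $w^{g(g+1)/2}$ possibilities for $X_2$ once $X_1$ and $k$ are given. If in addition $Q_1/Q_2\equiv1$ modulo $2p$, they are trivial, and the single measure $\mu$ forces $X_1\cong X_2$.
\end{remark}

\begin{remark}
Theorem \ref{residues} has no counterpart over global function fields. In characteristic $p$, the differentials belonging to the elements of $M$ are logarithmic, hence fixed by the Cartier operator. They are therefore defined over a finite extension of the field of definition of the curve, and all residues of algebraic regular differentials are algebraic.
\end{remark}

\begin{remark}\label{open}
We have not determined the polynomial relations between residues. Nor do we prove that the multiplicative periods $Q(\mu,\mu')$ are transcendental when $g\geq2$; in genus one this is the theorem of \cite{BDGP}. The argument of Section \ref{sec1} does not extend to the first question as it stands, since Step 4 uses that $W$ is a linear space.
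\end{remark}

\begin{thebibliography}{99}

\bibitem{AndreBetti} Y.~Andr\'e, \emph{$p$-adic Betti lattices}, in: $p$-adic analysis (Trento, 1989), Lecture Notes in Math. 1454, Springer, 1990, 23--63.

\bibitem{AndreG} Y.~Andr\'e, \emph{$G$-fonctions et transcendance}, J. Reine Angew. Math. \textbf{476} (1996), 95--125.

\bibitem{AndreSurvey} Y.~Andr\'e, \emph{$G$-functions, motives, and unlikely intersections -- old and new}, arXiv:2501.09867.

\bibitem{BDGP} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain and G.~Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996), 1--9.

\bibitem{Be75} D.~Bertrand, \emph{Un th\'eor\`eme de Schneider--Lang sur certains domaines non simplement connexes}, S\'em. Delange--Pisot--Poitou \textbf{16} (1974/75), exp.~G18.

\bibitem{Be76} D.~Bertrand, \emph{S\'eries d'Eisenstein et transcendance}, Bull. Soc. Math. France \textbf{104} (1976), 309--321.

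\bibitem{Be78} D.~Bertrand, \emph{Fonctions modulaires, courbes de Tate et ind\'ependance alg\'ebrique}, S\'em. Delange--Pisot--Poitou \textbf{19} (1977/78), exp.~36.

\bibitem{BL} S.~Bosch and W.~L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology \textbf{30} (1991), 653--698.

\bibitem{CK} G.~Cornelissen and J.~Kool, \emph{Measure-theoretic rigidity for Mumford curves}, Ergodic Theory Dynam. Systems \textbf{33} (2013); numbering as in arXiv:1106.4119.

\bibitem{DHK} S.~David, N.~Hirata-Kohno and M.~Kawashima, \emph{Linear independence of values of hypergeometric functions and arithmetic Gevrey series}, arXiv:2511.06534.

\bibitem{FP} C.~Fuchs and D.~H.~Pham, \emph{The $p$-adic analytic subgroup theorem revisited}, $p$-Adic Numbers Ultrametric Anal. Appl. \textbf{7} (2015), 143--156.

\bibitem{GvdP} L.~Gerritzen and M.~van der Put, \emph{Schottky groups and Mumford curves}, Lecture Notes in Math. 817, Springer, 1980.

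\bibitem{Hall} M.~Hall, Jr., \emph{Coset representations in free groups}, Trans. Amer. Math. Soc. \textbf{67} (1949), 421--432.

\bibitem{HW} A.~Huber and G.~W\"ustholz, \emph{Transcendence and linear relations of $1$-periods}, Cambridge Univ. Press, 2022.

\bibitem{Kiehl} R.~Kiehl, \emph{Theorem A und Theorem B in der nichtarchimedischen Funktionentheorie}, Invent. Math. \textbf{2} (1967), 256--273.

\bibitem{Kuusalo} T.~Kuusalo, \emph{Boundary mappings of geometric isomorphisms of Fuchsian groups}, Ann. Acad. Sci. Fenn. Ser. A I \textbf{545} (1973).

\bibitem{Lang} S.~Lang, \emph{Introduction to transcendental numbers}, Addison-Wesley, 1966.

\bibitem{MD} Yu.~Manin and V.~Drinfeld, \emph{Periods of $p$-adic Schottky groups}, J. Reine Angew. Math. \textbf{262/263} (1973), 239--247.

\bibitem{Masser} D.~Masser, \emph{Elliptic functions and transcendence}, Lecture Notes in Math. 437, Springer, 1975.

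\bibitem{Matev} T.~Matev, \emph{The $p$-adic analytic subgroup theorem and applications}, arXiv:1010.3156.

\bibitem{MM} B.~Mazur and W.~Messing, \emph{Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. 370, Springer, 1974.

\bibitem{MS} M.~Mohajer and A.~Sebbar, \emph{$p$-adic period conjectures for $1$-motives: integration and linear relations}, arXiv:2507.15020.

\bibitem{Mostow} G.~D.~Mostow, \emph{Strong rigidity of locally symmetric spaces}, Ann. of Math. Stud. 78, Princeton Univ. Press, 1973.

\bibitem{Mumford} D.~Mumford, \emph{An analytic construction of degenerating curves over complete local rings}, Compositio Math. \textbf{24} (1972), 129--174.

\bibitem{OpenAI} OpenAI, \emph{Monodromy and algebraic relations among periods}, preprint, December 2026.

\bibitem{Otal} J.-P.~Otal, \emph{Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative}, Rev. Mat. Iberoamericana \textbf{8} (1992), 441--456.

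\bibitem{Philippon} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383; errata and addenda, \textbf{115} (1987), 397--398.

\bibitem{Schneider} P.~Schneider, \emph{Rigid-analytic $L$-transforms}, in: Number theory (Noordwijkerhout, 1983), Lecture Notes in Math. 1068, Springer, 1984, 216--230.

\bibitem{Serre} J.-P.~Serre, \emph{Algebraic groups and class fields}, Grad. Texts in Math. 117, Springer, 1988.

\bibitem{Teitelbaum} J.~Teitelbaum, \emph{Values of $p$-adic $L$-functions and a $p$-adic Poisson kernel}, Invent. Math. \textbf{101} (1990), 395--410.

\bibitem{Tukia} P.~Tukia, \emph{Differentiability and rigidity of M\"obius groups}, Invent. Math. \textbf{82} (1985), 557--578.

\bibitem{Wang} Z.~Wang, \emph{Conditional proof of the full-denominator Lang--Rohrlich conjecture via a Fermat period matrix}, arXiv:2612.21122.

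\bibitem{Wu} G.~W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. \textbf{129} (1989), 501--517.

\end{thebibliography}

\end{document}
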